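\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\whG}{\widehat{\GG}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ww}{\mathrm{W}}
\newcommand{\vv}{\mathrm{V}}
\newcommand{\RM}{\widehat{\mathrm{R}}}
\newcommand{\Rz}{\mathrm{R}_z}
\newcommand{\un}{\mathbf{1}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\LdG}{\mathrm{L}^2(\GG)}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vN}{vN}

\newtheorem{theorem}{Theorem}[section]
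\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Triangular locally compact quantum groups are twists of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every second countable locally compact quantum group with a triangular $\mathrm{R}$-matrix is a twist of a locally compact group, and that the $\mathrm{R}$-matrix comes from a central element of order at most two. This is a non-compact counterpart of the theorems of Doplicher--Roberts and Etingof--Gelaki. No amenability, regularity or unimodularity is assumed. The main step is the construction of a symmetric fibre functor on the representation category. We obtain it from a branching random walk in the braided tensor powers of $\mathrm{L}^\infty(\GG)$.
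\end{abstract}

\maketitle

\section{Introduction}

Compact groups are characterised by the symmetry of their representation categories. Doplicher and Roberts showed in \cite{DR} that every symmetric $\mathrm{C}^*$-tensor category with conjugates and simple unit consists of the representations of a compact group, possibly with a sign inserted in the flip. Deligne proved algebraic versions of this result in \cite{Deligne1,Deligne2}. A well-known application is the theorem of Etingof and Gelaki \cite{EG}, according to which every semisimple triangular complex Hopf algebra is a Drinfeld twist of a group algebra. A similar principle in formal deformation theory goes back to Drinfeld \cite{Drinfeld}.

The natural setting for a non-compact version is the theory of locally compact quantum groups of Kustermans and Vaes \cite{KV,KVvN}. An $\mathrm{R}$-matrix $\RM$ for such a quantum group $\GG$ is a unitary which makes $\Rep(\GG)$ a braided category. De Commer and Krajczok \cite{DCK} used it to construct a braided tensor product of von Neumann algebras with an action of $\GG$. They showed that this product depends in general on the order of the factors, and that exchanging the factors amounts to replacing $\RM$ by $\RM^*_{[21]}$. The commutative case is thus the \emph{triangular} one, $\RM_{[21]}\RM=1$.

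There is an evident supply of triangular quantum groups. A locally compact group $G$ with a central element $z$, $z^2=1$, is triangular for the $\mathrm{R}$-matrix $\Rz$ which produces the graded flip. One can then twist $(G,z)$ by a dual unitary $2$-cocycle or, more generally, by a Galois co-object \cite{DCGalois,DCMorita}. The result can be far from a group, as the examples in \cite{BGNT} show. Our main result is that nothing else occurs: \emph{every second countable triangular locally compact quantum group is a twist of a pair $(G,z)$} (Theorem \ref{thm:main}; see Definition \ref{def:twist} for the precise meaning). Consequently, a second countable locally compact quantum group is a twist of a group if and only if it admits a triangular $\mathrm{R}$-matrix (Corollary \ref{cor:char}).

The theorems quoted above need dualisable objects. This includes their $\mathrm{W}^*$-categorical formulation in \cite[Section 9.3]{MW}, where the category is assumed to be generated by such objects. The regular representation of a non-compact group has no finite dimensional subrepresentations, so these theorems cannot be applied to it. We show that one can adjoin to $\Rep(\GG)$ a unit vector of the regular representation, in a way compatible with the symmetry. For a group, this means restricting representations to the stabiliser of the vector, which is compact. In general it produces a category to which the Doplicher--Roberts theorem applies.

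The difficulty is the existence of such a vector. A normal state on the $m$-th braided tensor power of $\mathrm{L}^\infty(\GG)$ can be used to replace a ``particle'' on $\GG$ by $m$ copies, each displaced by a random step $\mu$. Iterating gives a branching random walk. If $m\|\lambda(\mu)\|^2$ is large, where $\lambda$ is the regular representation, then suitable weighted sums over the particles converge, and their limit is the required vector. This is the mechanism of Kesten and Stigum \cite{KS}; see also \cite{MP}. The limit is commutative for the same reason as the averages in the quantum de Finetti theorem \cite{Stormer}.

Without amenability there is no evident reason for $m\|\lambda(\mu)\|^2$ ever to be large. To make it so, we copy a pair of particles and use each copy of the pair to guess the common starting point. For a symmetric random walk of finite entropy on a discrete group this works with subexponential loss, because the entropies $H_k$ of the convolution powers satisfy $2H_k-H_{2k}=o(k)$; see \cite{KaV}. We replace entropy by a doubling argument, in which the necessary lower bounds come from reflection positivity in the sense of \cite{OS}.

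The paper is organised as follows. Section \ref{sec:prel} collects the known results that we use. Section \ref{sec:fields} introduces fields and cloners, and Section \ref{sec:cloning} shows that cloning is possible with arbitrarily small polynomial loss (Theorem \ref{thm:clone}). The branching random walk is studied in Section \ref{sec:walk}. In Section \ref{sec:functor} we construct the symmetric fibre functor (Theorem \ref{thm:functor}), and in Section \ref{sec:group} we recover the group from it. Section \ref{sec:examples} contains examples. Two auxiliary lemmas are proved in the Appendix.

Inner products are linear in the second variable, $\omega_{\xi,\eta}=\la\xi|\cdot\eta\ra$ and $\omega_\xi=\omega_{\xi,\xi}$. The ordinary flip of Hilbert spaces is $\Sigma$. Leg numbers in square brackets always refer to ordinary flips, never to the braiding.

\section{Preliminaries}\label{sec:prel}

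\subsection{General preliminaries}
We follow the conventions of \cite{DCK}; the facts in this subsection can be found in \cite{KV,KVvN,Kustermans}. Throughout, $\GG$ is a \emph{second countable} locally compact quantum group, meaning that $M=\mathrm{L}^\infty(\GG)$ has separable predual. We write $\Delta$ for the comultiplication, $R$ for the unitary antipode, $\tau$ for the scaling group, $S=R\tau_{-i/2}$ for the antipode and $\delta$ for the modular element. The Haar integrals are $\vp$ (left) and $\psi=\vp\circ R$ (right). The GNS map, modular operator and modular conjugation of $\vp$ are $\Lambda,\nabla,J$. Hats refer to $\whG$. The Kac--Takesaki operators $\ww\in M\bar\otimes\wh M$ and $\vv\in\wh M'\bar\otimes M$ satisfy
\[
\Delta(x)=\ww^*(1\otimes x)\ww=\vv(x\otimes1)\vv^*,\qquad R(x)=\wh Jx^*\wh J\qquad(x\in M),
\]
\[
(\Delta\otimes\id)\ww=\ww_{[13]}\ww_{[23]},\quad
(\id\otimes\wh\Delta)\ww=\ww_{[13]}\ww_{[12]},\quad
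(\id\otimes\Delta)\vv=\vv_{[12]}\vv_{[13]},
\]
\begin{equation}\label{eq:J}
\ww^*=(\wh J\otimes J)\ww(\wh J\otimes J),\qquad
\vv_{[21]}=(\wh J\otimes\wh J)\ww^*(\wh J\otimes\wh J).
\end{equation}
Moreover $S((\id\otimes\omega)\ww)=(\id\otimes\omega)(\ww^*)$, the weight $\vp\circ\tau_s$ equals $e^{cs}\vp$ for a constant $c$, and a single one-parameter unitary group on $\LdG$ implements both $\tau$ and $\wh\tau$.

A \emph{representation} is a separable Hilbert space $Y$ with a unitary $U^Y\in M\bar\otimes\B(Y)$ such that $(\Delta\otimes\id)U^Y=U^Y_{[13]}U^Y_{[23]}$. Representations correspond to non-degenerate representations of the separable $\mathrm{C}^*$-algebra $\mathrm{C}_0^u(\whG)$. They form a tensor category $\Rep(\GG)$ with unit $\un$ and $U^{Y\otimes Z}=U^Y_{[12]}U^Z_{[13]}$. We put $\alpha_Y(x)=U^{Y*}(1\otimes x)U^Y$ for $x\in\B(Y)$.

\subsection{Convolution}
For $\mu,\nu\in M_*$ and $x\in M$ let $\mu*\nu=(\mu\otimes\nu)\Delta$ and
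\[
\check\mu=\mu\circ R,\qquad \mu^\circ(x)=\ov{\mu(\wh Jx\wh J)},\qquad\lambda(\mu)=(\mu\otimes\id)\ww,
\]
\[
P_\mu=(\id\otimes\mu)\Delta,\qquad P'_\mu=(\mu\otimes\id)\Delta,\qquad Q_\mu=P'_{\check\mu}P_\mu .
\]
Then $P_\mu P_\nu=P_{\mu*\nu}$, $P'_\mu P'_\nu=P'_{\nu*\mu}$ and $\lambda(\mu*\nu)=\lambda(\mu)\lambda(\nu)$. The maps $P_\mu$ and $P'_\nu$ commute, and $RP_\mu R=P'_{\check\mu}$, so $Q_\mu$ commutes with $R$. For positive $\mu$ we have $\mu^\circ=\check\mu$ and
\begin{equation}\label{eq:inv}
\vp\circ P'_\mu=\mu(1)\vp,\qquad\psi\circ P_\mu=\mu(1)\psi,\qquad\vp\circ P_\mu=\mu(\delta)\vp,
\end{equation}
the last identity provided that $\mu(\delta)<\infty$. In particular, $0\le f\le\vp$ implies $P_f(x)\le\vp(x)1$ for $x\ge0$. We also have $\Lambda(P'_\mu x)=(\mu\otimes\id)(\ww^*)\Lambda(x)$ for $x\in\mf N_\vp$ and $\mu\in M_*$.

Let $\mf M_\vp=\operatorname{span}\mf N_\vp^*\mf N_\vp$. For $t\in\mf M_\vp$ there is a unique $\vp_t\in M_*$ with $\vp_t(x)=\la J\Lambda(t)|\Lambda(x)\ra$ for $x\in\mf N_\vp$; indeed $\vp_{y^*y}=\omega_{J\Lambda(y)}$. For $t\ge0$ we have $0\le\vp_t\le\|t\|\vp$ and $\vp_t(1)=\vp(t)$. For $s,t\in\mf M_\vp$ we have $\vp_t(s)=\vp_s(t)$ and $\vp_{s^*}(s)=\|\nabla^{1/4}\Lambda(s)\|^2$. We will use strong left invariance in the two equivalent forms (Lemma \ref{lem:KMS})
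\begin{equation}\label{eq:KMS}
P_{\vp_t}(s)=R(P_{\vp_s}(t)),\qquad \vp_t(P'_\mu s)=\vp_s(P'_{\check\mu}t)\qquad(s,t\in\mf M_\vp,\ \mu\in M_*).
\end{equation}

By a \emph{test} we mean an element $t\in M$ with $0\le t\le1$, $R(t)=t$ and $\vp(t)<\infty$. The left ideal $\mf N_\vp\cap\mf N_\psi$ is $\sigma$-weakly dense, since it contains $xy$ whenever $x\in\mf N_\vp$ and $y$ is a Gaussian average of the unitaries $\delta^{is}$. Averaging an approximate unit of this ideal with its image under $R$, we see that $1$ is a $\sigma$-strong limit of tests.

\begin{lemma}\label{lem:h}
There is a non-zero test $h$ with the following properties.
\begin{enumerate}
\item The sesquilinear form $[\chi_1,\chi_2]=(\chi_1^\circ*\chi_2)(h)$ on $M_*$ is positive semidefinite, and $[\chi,\chi]>0$ if $\chi$ is positive and non-zero.
\item $\mu(h)\le\|\lambda(\mu)\|$ for every positive $\mu\in M_*$.
\end{enumerate}
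\end{lemma}

\begin{proof}
Take a non-zero test $t$ with $\vp(t)\le1$ and put $h=P_{\vp_t}(t)$. It is $R$-invariant by \eqref{eq:KMS}, and $\vp(h)=\psi(h)=\vp(t)^2$ by \eqref{eq:inv}. For $\chi\in M_*$ let $s=P'_{\check\chi}t\in\mf M_\vp$, so that $s^*=P'_{\chi^\circ}t$. By \eqref{eq:KMS},
\[
[\chi,\chi]=\vp_t(P'_\chi s^*)=\vp_{s^*}(s)\ge0 .
\]
If $\chi$ is positive and non-zero, then $\vp(s)=\chi(1)\vp(t)>0$, so the inequality is strict. Finally, $\mu(h)=\vp_t(P'_\mu t)=\la J\Lambda(t)|\lambda(\mu)^*\Lambda(t)\ra\le\|\lambda(\mu)\|$.
\end{proof}

\subsection{Triangular quantum groups and twists}
An \emph{$\mathrm{R}$-matrix} is a unitary $\RM\in\wh M\bar\otimes\wh M$ such that
\[
(\wh\Delta\otimes\id)\RM=\RM_{[13]}\RM_{[23]},\quad
(\id\otimes\wh\Delta)\RM=\RM_{[13]}\RM_{[12]},\quad
\RM\wh\Delta(\cdot)\RM^*=\wh\Delta^{op}.
\]
It is invariant under $\wh\tau_s\otimes\wh\tau_s$ and has a unique universal lift. The image of this lift, multiplied on the right by $\Sigma$, defines a unitary braiding $c_{Y,Z}\colon Y\otimes Z\to Z\otimes Y$ on $\Rep(\GG)$; see \cite[Sections 2.2 and 3]{DCK} and \cite{MRW}. We call $(\GG,\RM)$ \emph{triangular} if $\RM_{[21]}\RM=1$. By uniqueness of the lift, $c$ is then a symmetry.

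If $z$ is a self-adjoint unitary, we write $\Rz=\frac12(1\otimes1+1\otimes z+z\otimes1-z\otimes z)$. Thus $\Rz\Sigma$ is the graded flip for the grading given by $z$. We view elements of a locally compact group $G$ as unitaries in the group von Neumann algebra $\vN(G)$.

Following \cite{DCMorita}, a \emph{linking weak von Neumann bialgebra} is a von Neumann algebra $\mc Q$ with a projection $e$ and a coassociative normal $*$-homomorphism $\Delta_{\mc Q}\colon\mc Q\to\mc Q\bar\otimes\mc Q$. One requires that $e$ and $1-e$ have central support $1$, and that $\Delta_{\mc Q}(e)=e\otimes e$ and $\Delta_{\mc Q}(1-e)=(1-e)\otimes(1-e)$. It is said to \emph{link} the von Neumann bialgebras $e\mc Qe$ and $(1-e)\mc Q(1-e)$, and $\mc N=e\mc Q(1-e)$ is called a \emph{Galois co-object}.

\begin{definition}\label{def:twist}
We say that $\GG$ is a \emph{twist} of a locally compact group $G$ if there is a linking weak von Neumann bialgebra with $e\mc Qe=\vN(G)$ and $(1-e)\mc Q(1-e)=\wh M$ as von Neumann bialgebras. If $z\in G$ is central and $z^2=1$, we say that $(\GG,\RM)$ is a \emph{twist of $(G,z)$} if in addition
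\begin{equation}\label{eq:twist}
\Delta_{\mc Q}^{op}(T)\,\RM=\Rz\,\Delta_{\mc Q}(T)\qquad(T\in\mc N).
\end{equation}
\end{definition}

Suppose that $T\in\mc N$ satisfies $TT^*=e$ and $T^*T=1-e$. Then $\Omega=(T\otimes T)\Delta_{\mc Q}(T)^*$ is a dual unitary $2$-cocycle on $G$, and conjugation by $T$ gives
\begin{equation}\label{eq:cocycle}
(\wh M,\wh\Delta,\RM)\cong\bigl(\vN(G),\ \Omega\Delta_{\vN(G)}(\cdot)\Omega^*,\ \Omega_{[21]}\Rz\Omega^*\bigr).
\end{equation}
See \cite{DCK2} for the effect of twisting on actions. We will use two substantial results from the literature.

\begin{theorem}[\cite{DCMorita}]\label{thm:DC}
If two von Neumann bialgebras are linked and one of them is a locally compact quantum group, then so is the other.
\end{theorem}

\begin{theorem}[\cite{DR}, see also \cite{Muger}]\label{thm:DR}
Every symmetric $\mathrm{C}^*$-tensor category with conjugates, direct sums, subobjects and $\End(\un)=\CC$ admits a faithful unitary symmetric tensor functor to finite dimensional $\ZZ/2$-graded Hilbert spaces, with even maps and the graded flip.
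\end{theorem}

\section{Fields and cloners}\label{sec:fields}

From now on $(\GG,\RM)$ is triangular. Every permutation of the factors of a tensor product of representations is then realised by a canonical unitary intertwiner built from $c$. To let an intertwiner \emph{act on} some of the factors, we permute these factors next to each other and apply it there. By naturality of $c$, intertwiners acting on disjoint sets of factors commute. We will not specify the order of the factors when it plays no role, and we usually omit identity maps on the factors which are not involved.

\subsection{Fields}
Let $X$ and $X'$ be the space $\LdG$ with the representations $\ww$ and $\vv_{[21]}$. They are unitarily equivalent by \eqref{eq:J}, and $\End(X)=\wh M'$, $\End(X')=\wh M$. For a representation $Y$, let $Y_0$ be the same space with the trivial representation. The identity $(\Delta\otimes\id)U^Y=U^Y_{[13]}U^Y_{[23]}$ shows that
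\[
U^Y\colon X\otimes Y_0\to X\otimes Y,\qquad (U^Y)^*_{[21]}\colon Y_0\otimes X'\to Y\otimes X'
\]
are intertwiners (Fell absorption). Hence every $\xi\in Y$ gives intertwiners
\[
\ell_\xi=U^Y(\,\cdot\otimes\xi)\colon X\to X\otimes Y,\qquad
r_\xi=(U^Y)^*_{[21]}(\xi\otimes\cdot\,)\colon X'\to Y\otimes X' .
\]

\begin{definition}
An intertwiner $X\otimes Y\to X\otimes Z$ is a \emph{left field} if it lies in $M\bar\otimes\B(Y,Z)$. An intertwiner $Y\otimes X'\to Z\otimes X'$ is a \emph{right field} if it lies in $\B(Y,Z)\bar\otimes M$. More generally, an intertwiner is a left (right) field \emph{in a marked factor} $X$ (or $X'$) if it becomes one when this factor is permuted to the first (last) place.
\end{definition}

Being a field in a marked factor is preserved by composition and adjoints, and every intertwiner acting on the other factors has this property. The map $\ell_\xi$ is a left field and $r_\xi$ is a right field. For $y\in M$, the operator
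\[
n(y)=\Delta^{op}(y)=U^{X'}(1\otimes y)U^{X'*}\in\End(X\otimes X')\cap(M\bar\otimes M)
\]
is both a left and a right field. For $\mu,\nu\in M_*$ we have
\begin{equation}\label{eq:noise}
(P_\mu\otimes P'_\nu)n(y)=n(P_\mu P'_\nu y),\qquad (P_\mu\otimes\id)\ell_\xi=\ell_{\lambda(\mu)\xi}\quad(\xi\in X),
\end{equation}
and the first formula remains true if $P'_\nu$ is omitted on both sides.

For positive $f\in M_*$ we extend $P_f$ and $P'_f$ to completely positive maps on $\B(X)$ and $\B(X')$:
\[
\Theta_f(x)=(\id\otimes f)(\vv(x\otimes1)\vv^*),\qquad\Theta'_f(x)=(f\otimes\id)(\ww^*(1\otimes x)\ww).
\]
Then $\Theta_f\Theta_{f'}=\Theta_{f*f'}$, and $\wh J\Theta_f(x)\wh J=\Theta'_{\check f}(\wh Jx\wh J)$ by \eqref{eq:J}. As the first leg of $\vv$ lies in $\wh M'$, we can write $\Theta_f(x)=\sum_ka_k^*xa_k$ with $a_k\in\End(X)$. Therefore $\Theta_f$ can be applied to a marked factor $X$ of an intertwiner regardless of its position. It acts by $P_f$ on left fields in this factor, and it preserves the property of being a field in any other factor. The same remarks apply to $\Theta'_f$.

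\subsection{Cloners}
Define $\iota_m\colon M\to\B(X^{\otimes m})$ by $\iota_m(x)=1\otimes x$. Let $\iota_i$ be the conjugate of $\iota_m$ by a permutation which moves the $i$-th factor to the last place. These are the canonical embeddings of $M$ into its $m$-th braided tensor power, and
\begin{equation}\label{eq:equiv}
\alpha_{X^{\otimes m}}\circ\iota_i=(\id\otimes\iota_i)\Delta .
\end{equation}
If $d\colon X\otimes Y\to X\otimes Z$ is a left field, then its copy $d^{(i)}$ acting on the $i$-th factor of $X^{\otimes m}$ and on $Y$ equals $(\iota_i\otimes\id)d$.

\begin{definition}
An \emph{$m$-cloner of $X$} with \emph{marginals} $\mu_1,\dots,\mu_m$ (normal states on $M$) is an isometric intertwiner $\mc V\colon X\to E\otimes X^{\otimes m}$, for some representation $E$, such that
\[
\mc V^*(1\otimes\iota_i(x))\mc V=P_{\mu_i}(x)\qquad(x\in M,\ 1\le i\le m).
\]
The $m$ factors $X$ are its \emph{outputs}. Cloners $X'\to X'^{\otimes m}\otimes E$ are defined in the same way, with the first place instead of the last and $P'$ instead of $P$.
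\end{definition}

It follows that $\mc V^*d^{(i)}\mc V=(P_{\mu_i}\otimes\id)d$ for every left field $d$. The analogous formula holds for cloners of $X'$ and right fields. Let $\gamma(s)=\pi^{-1/2}e^{-s^2}$.

\begin{lemma}\label{lem:cloners}\noindent
\begin{enumerate}
\item For every normal state $\omega$ on $\B(X^{\otimes m})$ there is a cloner with marginals $\omega\iota_i$. If $\omega=\omega_\zeta$, one can take $\ell_\zeta$.
\item For $\omega$ as above, there is also a cloner all of whose marginals equal $\frac1m\sum_i\int\gamma(s)\,\omega\iota_i\tau_s\,ds$.
\item Applying cloners to the outputs of a cloner of $X$ gives a cloner. An output with marginal $\mu$, followed by an output with marginal $\nu$, gives the marginal $\mu*\nu$.
\item There is a normal state $\mu$ with the following property. If $\nu$ is a convolution product of normal states, at least $k$ of which equal $\mu$, then $X$ has a $2^k$-cloner with all marginals equal to $\nu$. There is a normal state $\mu'$ with the same property for $X'$.
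\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\omega=\omega_\zeta(1\otimes\cdot)$ with $\zeta\in\ell^2\otimes X^{\otimes m}$, where $\ell^2$ carries the trivial representation and can be omitted for a vector state. Then $\ell_\zeta^*(1\otimes1\otimes y)\ell_\zeta=(\id\otimes\omega)\alpha_{X^{\otimes m}}(y)$, and we apply \eqref{eq:equiv}.

(2) Cyclic permutations of the factors permute the maps $\iota_i$. Let $u_s$ implement $\tau_s$ and $\wh\tau_s$. Then $u_s\otimes u_s$ commutes with $c_{X,X}=\RM\Sigma$, so $\operatorname{Ad}(u_s^{\otimes m})\iota_i=\iota_i\tau_s$. Average $\omega$ over these automorphisms and use (1).

(3) Move the output in question to the last place at both stages. The cloners applied to the other outputs are isometries acting on earlier factors. Hence the compression of $1\otimes x$ is $P_\mu P_\nu(x)$.

(4) By (2) there is a $2$-cloner with equal marginals $\mu$. By (1), every normal state is the marginal of a $1$-cloner. Now apply (3). For $X'$ use the same arguments with $r_\zeta$ and the maps $y\mapsto U^Y(1\otimes y)U^{Y*}$ in place of $\ell_\zeta$ and $\alpha_Y$. These maps restrict to $\Delta^{op}$ on $M\subseteq\B(X')$, and the order of convolution in (3) is reversed.
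\end{proof}

\section{Cloning with small loss}\label{sec:cloning}

This section is the core of the paper. Its aim is the following result.

\begin{theorem}\label{thm:clone}
Let $b\in M$ be non-zero with $0\le b\le1$ and $\vp(b)<\infty$, and let $\eps>0$. There are arbitrarily large powers of two $m$ for which $\B(X^{\otimes m})$ has a normal state $\wt\omega$ with
\[
\wt\omega(\iota_i(b))\ge m^{-\eps}\qquad(1\le i\le m).
\]
\end{theorem}

Informally, the proof runs as follows. Two particles $X,X'$ perform mirror images of a random walk $\nu$, and a test $t$ describes a set of likely displacements. To guess the starting point, we let both particles walk back along all elements of $t$ and keep the cases in which they meet. If there are few ways to meet, the guess is good. If there are many, we obtain an unexpectedly small test for a walk of twice the length. The second alternative cannot occur at every scale.

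\subsection{Fixed data}
The objects in this subsection depend only on $(\GG,\RM)$ and $b$. Fix $h$ as in Lemma \ref{lem:h}. By Lemma \ref{lem:moments} there is a unit vector $\zeta\in X\otimes X$ such that the marginals $\beta_1,\beta_2$ of the cloner
\[
\mc C=\ell_\zeta\colon X\to E\otimes X\otimes X\qquad(E=X)
\]
satisfy $\beta_i(\delta)<\infty$. By \eqref{eq:inv}, the number $C_0=\vp(P_{\beta_1}b)$ is finite and $h_1=Q_{\beta_2}h$ is a test.

Let $K=X'\otimes X$. We call its first factor the \emph{reference}. Let $B\in\End(X'\otimes E\otimes X)$ be $n(b)$ acting on the first output of $\mc C$ and on the reference. Define normal completely positive maps $M\to\B(K)$ by
\[
\Psi(x)=(1\otimes\mc C)^*(B\otimes x)(1\otimes\mc C),\qquad
\Psi_0(x)=(1\otimes\mc C)^*(1\otimes x)(1\otimes\mc C)=1\otimes P_{\beta_2}(x),
\]
where $x$ acts on the second output. Since $0\le B\le1$, the difference $\Psi_0-\Psi$ is completely positive. By \eqref{eq:noise}, $\Psi(1)$ is $n(P_{\beta_1}b)$ acting on $X$ and the reference. It is non-zero because $\psi(P_{\beta_1}b)=\psi(b)>0$. We let $\Theta_f$ act on the factor $X$ of $K$. Then
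\begin{equation}\label{eq:C0}
\|\Theta_f\Psi(1)\|=\|P_fP_{\beta_1}b\|\le C_0\qquad(0\le f\le\vp).
\end{equation}

Choose a faithful normal state $\omega_0$ on $\B(K)$. Put $\omega=\omega_0(1\otimes\cdot)|_M$, $\chi_0=\omega_0\Psi$ and
\[
b_1=\Psi(P'_{\check\chi_0}h),\qquad b_2=(\omega_0\otimes\id)\bigl(\vv_{[23]}(b_1\otimes1)\vv_{[23]}^*\bigr)\in M^+ .
\]
We have $0\le b_1\le\Psi(1)$ and $\omega_0(b_1)=[\chi_0,\chi_0]\in(0,1]$. Hence $b_2\neq0$. As $f(b_2)=\omega_0\Theta_f(b_1)$, inequality \eqref{eq:C0} gives $\vp(b_2)\le C_0$. We can therefore define the normal state
\[
\kappa=\vp(b_2)^{-1}\vp_{b_2}\le\vp(b_2)^{-1}\vp .
\]

Next we introduce mirror images. Let $K'=X'\otimes\LdG$, where the second factor is regarded only as a Hilbert space. Let $j\colon K\to K'$ be the antiunitary $\xi\otimes\eta\mapsto\wh J\eta\otimes\wh J\xi$. For $\rho\in\B(K)_*$ and $\Phi\colon M\to\B(K)$ put
\[
\rho^\circ(y)=\ov{\rho(j^{-1}yj)},\qquad\Phi^\circ(x)=j\Phi(\wh Jx\wh J)j^{-1}.
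\]
These operations preserve (complete) positivity, and
\[
(\rho\Phi)^\circ=\rho^\circ\Phi^\circ,\quad(\rho\Theta_f)^\circ=\rho^\circ\Theta'_{\check f},\quad(\Theta_f\Phi)^\circ=\Theta'_{\check f}\Phi^\circ,\quad\Psi_0^\circ(x)=P'_{\check\beta_2}(x)\otimes1 .
\]
The two middle factors of $K\otimes K'$ are $X\otimes X'$. We call them the \emph{pair}, and we let $n(y)$ act on them. For a normal state $\nu$ on $M$ define a state on $\B(K\otimes K')$ by
\[
\sigma_\nu=(\omega_0\otimes\omega_0^\circ)(\Theta_\nu\otimes\Theta'_{\check\nu}).
\]
With $\theta=\check\omega*\omega$ we have
\begin{equation}\label{eq:sigma}
\sigma_\nu(n(y))=(\check\nu*\theta*\nu)(y)\qquad(y\in M).
\end{equation}

\subsection{Proof of Theorem \ref{thm:clone}}
For a test $t$, write $f=\vp_t$ and define positive elements
\[
F_t=\bigl(\Theta_f\Psi\otimes(\Theta_f\Psi)^\circ\bigr)(n(h))\in\B(K\otimes K'),\qquad g_t=Q_f(h_1)\in M .
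\]
We proceed in three claims.

\medskip
\emph{Claim 1.} For every test $t$ and every normal state $\nu$,
\[
\sigma_\nu(F_t)\ge\vp(b_2)^2\,(\check\nu*\kappa)(t)^2,\qquad\|F_t\|\le C_0^2,\qquad R(g_t)=g_t,\qquad\vp(g_t)=\vp(h_1)\vp(t)^2 .
\]

\emph{Proof of Claim 1.} Let $\chi=\omega_0\Theta_{\nu*f}\Psi$. Then $\sigma_\nu(F_t)=(\chi\otimes\chi^\circ)(n(h))=[\chi,\chi]$. By \eqref{eq:KMS},
\[
[\chi_0,\chi]=\chi(P'_{\check\chi_0}h)=(\nu*f)(b_2)=\vp_t(P'_\nu b_2)=\vp_{b_2}(P'_{\check\nu}t)=\vp(b_2)\,(\check\nu*\kappa)(t).
\]
Since $[\chi_0,\chi_0]\le1$, the first inequality is the Cauchy--Schwarz inequality for the form of Lemma \ref{lem:h}. The second follows from \eqref{eq:C0}, because $f\le\vp$ and $h\le1$. The element $g_t$ is $R$-invariant since $Q_f$ commutes with $R$. Finally, \eqref{eq:inv} and \eqref{eq:KMS} give
\[
\vp(g_t)=\vp(t)\,\vp(P_{\vp_t}h_1)=\vp(t)\,\psi(P_{\vp_{h_1}}t)=\vp(t)\vp(h_1)\psi(t),
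\]
and $\psi(t)=\vp(t)$. \qed

\medskip
\emph{Claim 2.} Assume that $X$ has an $m$-cloner with all marginals $\nu$ and that $X'$ has an $m$-cloner with all marginals $\check\nu$. Let $t$ be a test, $L>0$ and $w=n(1_{[0,L]}(g_t))$. Then $\B(X^{\otimes m})$ has a normal state $\wt\omega$ with $\wt\omega(\iota_i(b))\ge L^{-1}\sigma_\nu(wF_tw)$ for all $i$.

\medskip
\emph{Proof of Claim 2.} Let $f'=\check\beta_2*\check f$, so that $P'_{f'}=P'_{\check f}P'_{\check\beta_2}$. Choose intertwiners $a\colon X\to X\otimes\ell^2$ and $a'\colon X'\to X'\otimes\ell^2$ with
\[
a^*(x\otimes1)a=\Theta_f(x),\qquad a'^*(x\otimes1)a'=\Theta'_{f'}(x).
\]
Starting from $X\otimes X'$, apply successively $L^{-1/2}w$, then $a\otimes a'$, then $\mc C$ on the factor $X$, and then $n(h)^{1/2}$ on the second output of $\mc C$ and the factor $X'$. After moving the first output of $\mc C$ to the last place, we obtain an intertwiner
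\[
\mc S\colon X\otimes X'\to E'\otimes X .
\]
By \eqref{eq:noise} we have $\mc S^*\mc S=L^{-1}w\,n(g_t)\,w\le1$.

Now add the reference. Let $O=\mc S^*n(b)\mc S$, where $n(b)$ acts on the last factor of $E'\otimes X$ and on the reference. This copy of $n(b)$ and the copy of $n(h)^{1/2}$ in $\mc S$ act on disjoint factors. Hence, on $K\otimes X'$,
\begin{equation}\label{eq:O}
O=L^{-1}w\,(\Theta_f\otimes\Theta'_{f'})\bigl((1\otimes\mc C\otimes1)^*(B\otimes n(h))(1\otimes\mc C\otimes1)\bigr)\,w .
\end{equation}
In other words, $O\otimes1=L^{-1}w\,(\Theta_f\Psi\otimes(\Theta_f\Psi_0)^\circ)(n(h))\,w$. As $\Psi_0-\Psi$ is completely positive,
\begin{equation}\label{eq:dom}
O\otimes1\ge L^{-1}wF_tw .
\end{equation}

Formula \eqref{eq:O} shows that $O$ is a right field in the factor $X'$ of the pair. It is also a left field in the factor $X$. Indeed, $\mc C=\ell_\zeta$ is a left field from $X$ to the factor $E$, the operator $B\otimes n(h)$ acts on factors other than $E$, and $w$ is a left field; moreover $\Theta_f$ and $\Theta'_{f'}$ preserve this property.

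Apply the two given cloners to the pair, leaving the reference alone. Let $O^{(i)}$ be the copy of $O$ acting on the two $i$-th outputs and on the reference. Since $O$ is a field in both factors of the pair, the compression of $O^{(i)}$ by the cloners is $(\Theta_\nu\otimes\Theta'_{\check\nu})(O)$. Next complete $\mc S$ to the isometric intertwiner
\[
\wt{\mc S}=\mc S\oplus c_{X,X'}(1-\mc S^*\mc S)^{1/2}\colon X\otimes X'\to(E'\oplus X')\otimes X ,
\]
which satisfies $\wt{\mc S}^*n(b)\wt{\mc S}\ge O$, and apply it to each of the $m$ pairs of outputs. After a permutation we have an isometric intertwiner
\[
\mc W\colon K\otimes X'\to E''\otimes X^{\otimes m}\otimes X',
\]
with the reference in the last place, such that $\mc W^*n(b)^{(i)}\mc W\ge(\Theta_\nu\otimes\Theta'_{\check\nu})(O)$ for all $i$. Define a normal state on $\B(X^{\otimes m})$ by
\[
\wt\omega(x)=(\omega_0\otimes\omega_0^\circ)\Bigl(\mc W^*\bigl(1\otimes\alpha_{X^{\otimes m}}(x)_{[21]}\bigr)\mc W\otimes1\Bigr).
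\]
By \eqref{eq:equiv} we have $\alpha_{X^{\otimes m}}(\iota_i(b))_{[21]}=(\iota_i\otimes\id)n(b)=n(b)^{(i)}$. Thus $\wt\omega(\iota_i(b))\ge\sigma_\nu(O\otimes1)$, and \eqref{eq:dom} finishes the proof. \qed

\medskip
We now choose the random walks. Fix $C\ge1$ with
\[
\vp(h_1)\le C,\qquad4\max(1,C_0^2)\le C\vp(b_2)^2 .
\]
Let $k$ be any integer with $2^{k\eps/2}\ge(2C)^2$. For $l\ge0$ put
\[
m_l=2^{k2^l},\qquad L_l=m_l^{\eps/2},\qquad p_l=C(2C)^{-2^l}.
\]
Then $p_0=\frac12$ and $p_{l+1}=p_l^2/C\ge m_l^{-\eps/2}$. With $\mu,\mu'$ as in Lemma \ref{lem:cloners}(4), define normal states
\[
\eta_0=(\mu*\check\mu'*\mu'*\check\mu)^{*k},\qquad\eta_{l+1}=\eta_l*\theta*\eta_l,\qquad\nu_l=\eta_l*\kappa,\qquad\varrho_l=\check\kappa*\eta_l*\kappa .
\]
Each $\eta_l$ is $R$-invariant and has at least $k2^l$ factors $\mu$ and at least $k2^l$ factors $\mu'$. So the assumption of Claim 2 holds for $\nu=\nu_l$ and $m=m_l$. Furthermore $\check\nu_l*\kappa=\varrho_l$, and \eqref{eq:sigma} reads $\sigma_{\nu_l}(n(y))=\varrho_{l+1}(y)$.

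Choose a test $t_0$ with $\varrho_0(t_0)\ge p_0$, and define recursively
\[
t_{l+1}=1_{(L_l,\infty)}(g_{t_l}),\qquad w_l=n(1-t_{l+1}).
\]
By Claim 1, each $t_{l+1}$ is a test and
\begin{equation}\label{eq:vol}
\vp(t_{l+1})\le C\vp(t_l)^2/L_l .
\end{equation}

\medskip
\emph{Claim 3.} There is $l$ such that $\sigma_{\nu_l}(w_lF_{t_l}w_l)\ge p_{l+1}$.

\medskip
\emph{Proof of Claim 3.} Suppose not. We show by induction that $\varrho_l(t_l)\ge p_l$ for all $l$. Assume this for $l$, and write $\sigma=\sigma_{\nu_l}$ and $F=F_{t_l}$. By Claim 1 and the choice of $C$,
\[
\sigma(F)\ge\vp(b_2)^2p_l^2\ge4\max(1,C_0^2)\,p_{l+1}.
\]
The triangle inequality for the seminorm $x\mapsto\sigma(x^*x)^{1/2}$, applied to $F^{1/2}=F^{1/2}w_l+F^{1/2}n(t_{l+1})$, gives
\[
\sigma(F)^{1/2}\le\sigma(w_lFw_l)^{1/2}+C_0\,\varrho_{l+1}(t_{l+1})^{1/2}.
\]
The first summand is less than $p_{l+1}^{1/2}$, so $\varrho_{l+1}(t_{l+1})\ge p_{l+1}$.

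Since $\kappa\le\vp(b_2)^{-1}\vp$, left invariance gives $\varrho_l\le\vp(b_2)^{-1}\vp$. Hence $\vp(t_l)\ge\vp(b_2)p_l$, and
\[
\liminf_{l\to\infty}\,(C\vp(t_l))^{1/2^l}\ge\tfrac1{2C}.
\]
On the other hand, \eqref{eq:vol} says that $(C\vp(t_{l+1}))^{1/2^{l+1}}\le2^{-k\eps/4}(C\vp(t_l))^{1/2^l}$. So this sequence tends to $0$, a contradiction. \qed

\medskip
For $l$ as in Claim 3, Claim 2 gives a normal state on $\B(X^{\otimes m_l})$ with $\wt\omega(\iota_i(b))\ge p_{l+1}/L_l\ge m_l^{-\eps}$. As $k$ can be taken arbitrarily large, Theorem \ref{thm:clone} is proved. \qed

\subsection{The Kesten--Stigum condition}
We will use the theorem through the following consequence.

\begin{corollary}\label{cor:KS}
There are a cloner of $X$ with marginals $\mu_1,\dots,\mu_m$ and numbers $a_1,\dots,a_m\in\CC$ such that the operator $A=\sum_ia_i\lambda(\mu_i)$ is positive and
\[
\sum_i|a_i|^2<1<\|A\| .
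\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:clone} to $b=\int\gamma(s)\tau_s(h)\,ds$ and $\eps=\frac18$, with $m$ large. By Lemma \ref{lem:cloners}(2) there is an $m$-cloner all of whose marginals equal
\[
\wt\mu=\int\gamma(s)\,\mu\tau_s\,ds,\qquad\text{where }\mu=\frac1m\sum_i\wt\omega\iota_i .
\]
Lemma \ref{lem:h}(2) gives $\|\lambda(\wt\mu)\|\ge\wt\mu(h)=\mu(b)\ge m^{-1/8}$.

The functional $\wt\mu\circ S$ extends to an element $\rho\in M_*$ with $\|\rho\|\le\int|\gamma(s+\frac i2)|\,ds<2$, and $\lambda(\rho)=\lambda(\wt\mu)^*$. Write $\rho=\sum_{r=0}^3\mathrm{i}^rc_r\rho_r$ with normal states $\rho_r$ and $0\le c_r\le2$. Divide the outputs into four groups of equal size. To each output in the $r$-th group apply a $1$-cloner with marginal $\rho_r$, and give it the weight $a_i=4\,\mathrm{i}^rc_r/m$. Then
\[
A=\lambda(\wt\mu)\lambda(\wt\mu)^*\ge0,\qquad\|A\|^2\ge m^{-1/2},\qquad\sum_i|a_i|^2\le64/m .
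\]
For large $m$ we have $\sum_i|a_i|^2<\|A\|^2$. It remains to multiply all $a_i$ by a suitable positive constant.
\end{proof}

\section{Branching random walk}\label{sec:walk}

Let $H$ be a representation. We say that intertwiners $f\colon H\otimes Y\to H\otimes Y'$ and $g\colon H\otimes Z\to H\otimes Z'$ \emph{commute over $H$} if the two maps $H\otimes Y\otimes Z\to H\otimes Y'\otimes Z'$, obtained by letting $f$ and $g$ act in the two possible orders, are equal.

\begin{theorem}\label{thm:v}
There are a representation $H$ and a non-zero intertwiner $v\colon H\to H\otimes X$ which commutes over $H$ with $v$ and with $v^*$.
\end{theorem}

\begin{proof}
Take $\mc V$, $a_i$ and $A$ as in Corollary \ref{cor:KS}, and let $a=\sum_i|a_i|^2<1$. Choose a unit vector $\xi\in X$ in the spectral subspace of $A$ for $[1,\infty)$, and put $\xi_k=A^{-k}\xi$. Then $\|\xi_k\|\le1$.

Let $Y=\un\oplus X$. For $\eta\in X$ let $d(\eta)\in\End(X\otimes Y)$ be the self-adjoint left field with zero diagonal corners and off-diagonal corners $\ell_\eta$ and $\ell_\eta^*$. It is $\RR$-linear in $\eta$ and $\|d(\eta)\|=\|\eta\|$. By \eqref{eq:noise},
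\begin{equation}\label{eq:mart}
\mc V^*\Bigl(\sum_id(a_i\eta)^{(i)}\Bigr)\mc V=d(A\eta).
\end{equation}

Put $H_0=X$. Inductively, $H_k$ is the tensor product of an auxiliary representation and $m^k$ copies of $X$, indexed by the words $I=i_1\dots i_k$. Applying $\mc V$ to each of these copies gives $H_{k+1}$ and an isometric intertwiner $\mc V_k\colon H_k\to H_{k+1}$. Let $H$ be the inductive limit. With $a_I=a_{i_1}\cdots a_{i_k}$ define
\[
D_k=\sum_{|I|=k}d(a_I\xi_k)^{(I)}\in\End(H_k\otimes Y).
\]
By \eqref{eq:mart} we have $\mc V_k^*D_{k+1}\mc V_k=D_k$, so $\|D_k\|\ge\|D_0\|=1$.

The difference $D_{k+1}\mc V_k-\mc V_kD_k$ is a sum of terms $e_I$, $|I|=k$. The term $e_I$ acts as $\mc V$ on all copies other than the $I$-th one. On the $I$-th copy and $Y$ it acts as
\[
\sum_id(a_Ia_i\xi_{k+1})^{(i)}\mc V-\mc Vd(a_I\xi_k).
\]
This operator has norm at most $C|a_I|$, where $C=1+\sum_i|a_i|$, and it is annihilated by $\mc V^*$ by \eqref{eq:mart}. If $I'\ne I$, then $e_{I'}^*$ acts as $\mc V^*$ on the outputs of the $I$-th copy, and this can be applied before the rest of $e_{I'}^*$. Hence $e_{I'}^*e_I=0$, and
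\[
\|D_{k+1}\mc V_k-\mc V_kD_k\|^2\le C^2\sum_{|I|=k}|a_I|^2=C^2a^k .
\]

Regard $H_k$ as a subspace of $H$. By Duhamel's formula, $e^{isD_{k+1}}$ and $e^{isD_k}$ differ on $H_k\otimes Y$ by at most $|s|Ca^{k/2}$ in norm. So there are isometric intertwiners $u_s$ of $H\otimes Y$ with
\begin{equation}\label{eq:approx}
\bigl\|(u_s-e^{isD_k})|_{H_k\otimes Y}\bigr\|\le|s|\eps_k,\qquad\eps_k=C\sum_{l\ge k}a^{l/2}\xrightarrow[k\to\infty]{}0 .
\end{equation}
This estimate implies $u_su_{s'}=u_{s+s'}$. In particular $u_s^*=u_{-s}$.

Now consider the two copies of $D_k$ on $H_k\otimes Y\otimes Y$ which act on $H_k$ and on one of the factors $Y$. Their summands with different indices $I$ act on disjoint factors. The commutator of the two copies therefore has norm at most $2\sum_I|a_I|^2=2a^k$. By \eqref{eq:approx}, $u_s$ and $u_{s'}$ commute over $H$ for all $s,s'$.

Let $v\colon H\otimes\un\to H\otimes X$ be the corresponding corner of $u_s$. It commutes over $H$ with $v$ and $v^*$. Fix $k$ with $\eps_k<1$. The same corner of $D_k$ has norm $\|D_k\|\ge1$, so \eqref{eq:approx} gives $\|v\|\ge|s|(1-\eps_k)-O(s^2)$. Thus $v\neq0$ for small $s\ne0$.
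\end{proof}

\section{Symmetric fibre functor}\label{sec:functor}

A $*$-functor is called \emph{normal} if it is $\sigma$-weakly continuous on morphism spaces. In this section we prove the following.

\begin{theorem}\label{thm:functor}
There is a faithful normal unitary symmetric tensor functor from $\Rep(\GG)$ to the category of separable $\ZZ/2$-graded Hilbert spaces, with even maps and the graded flip.
\end{theorem}

\subsection{Adjoining a vector}
Let $(H,v)$ be as in Theorem \ref{thm:v}. Consider the smallest family of $\sigma$-weakly closed subspaces
\[
\DD(Y,Y')\subseteq\Hom(H\otimes Y,H\otimes Y')
\]
which contains $v$ and all $1_H\otimes t$ with $t\in\Hom(Y,Y')$, and which is closed under composition, adjoints and $f\mapsto f\otimes1_Z$.

The generators $v$, $v^*$ and $1_H\otimes t$ commute with each other over $H$. Commutation with a given intertwiner is preserved by sums, $\sigma$-weak limits, composition and $f\mapsto f\otimes1_Z$. So any two morphisms of $\DD$ commute over $H$. We define their tensor product as the common value of the two composites. This makes $\DD$ a symmetric $\mathrm{C}^*$-tensor category with symmetry $1_H\otimes c$. Its endomorphism algebras are von Neumann algebras, and its tensor product is normal in each variable. The functor $t\mapsto1_H\otimes t$ from $\Rep(\GG)$ to $\DD$ is faithful, normal, tensor and symmetric, and $v$ is a morphism $\un\to X$ in $\DD$.

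\begin{lemma}\label{lem:simple}
One can choose $(H,v)$ so that $\DD(\un,\un)=\CC$ and $v^*v=1$.
\end{lemma}

\begin{proof}
Let $v_k\colon H\to H\otimes X^{\otimes k}$ be the $k$-th tensor power of $v$ in $\DD$. In any word in the generators, the commutation relations allow us to apply all copies of $v$ first and all copies of $v^*$ last. Hence $\mc Z=\DD(\un,\un)$ is the $\sigma$-weakly closed span of the operators
\begin{equation}\label{eq:words}
v_k^*(1\otimes t)v_l,\qquad t\in\Hom(X^{\otimes l},X^{\otimes k}),\ k,l\ge0 .
\end{equation}
It is an abelian von Neumann subalgebra of $\End(H)$, and $(y\otimes1)v=vy$ for $y\in\mc Z$.

Write $H=\int^\oplus H_x\,dx$ with diagonal algebra $\mc Z$. As $\mathrm{C}_0^u(\whG)$ is separable, this is a direct integral of representations, and $v=\int^\oplus v_x\,dx$. For almost all $x$, the map $v_x$ is an intertwiner which commutes over $H_x$ with $v_x$ and $v_x^*$. Choose countable $\sigma$-weakly dense subsets of the unit balls of the spaces $\Hom(X^{\otimes l},X^{\otimes k})$. For almost all $x$, the operators \eqref{eq:words} built from $v_x$ are scalar for $t$ in these subsets, hence for all $t$. Choose such an $x$ with $v_x\neq0$, and replace $(H,v)$ by $(H_x,v_x/\|v_x\|)$.
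\end{proof}

We fix such a pair and complete $\DD$ with respect to subobjects.

\subsection{Dualisable objects}
Call a morphism $Y\to Y'$ of $\DD$ \emph{nuclear} if it has the form
\[
(1_{Y'}\otimes\epsilon)(\zeta\otimes1_Y),\qquad\zeta\colon\un\to Y'\otimes Z,\quad\epsilon\colon Z\otimes Y\to\un .
\]
Nuclear morphisms are stable under composition on either side with arbitrary morphisms.

\begin{lemma}\label{lem:nuclear}
For every representation $Y$, the identity of $Y$ lies in the $\sigma$-weakly closed span of the nuclear elements of $\DD(Y,Y)$.
\end{lemma}

\begin{proof}
We first work in $\Rep(\GG)$. For a representation $Z$ and $\xi,\eta\in Z$, the identity $(\Delta\otimes\id)U^Z=U^Z_{[13]}U^Z_{[23]}$ gives
\begin{equation}\label{eq:overlap}
(1_X\otimes r_\eta^*)(\ell_\xi\otimes1_{X'})=n\bigl((\id\otimes\omega_{\eta,\xi})U^Z\bigr).
\end{equation}
For $\xi,\eta\in Y$ and $y\in M$ define
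\[
N(\xi,y,\eta)=(\ell_\xi\otimes1_{X'})\,n(y)\,(1_X\otimes r_\eta^*)\in\End(X\otimes Y\otimes X').
\]
Suppose that $y=(\id\otimes\omega_{\eta',\xi'})\ww$. By \eqref{eq:overlap} with $Z=X$,
\begin{equation}\label{eq:snake}
N(\xi,y,\eta)=(1_X\otimes1_Y\otimes\epsilon_0)(\zeta_0\otimes1_Y\otimes1_{X'}),
\end{equation}
where
\[
\zeta_0=(\ell_\xi\otimes1_Z)\ell_{\xi'}\colon X\to X\otimes Y\otimes Z,\qquad
\epsilon_0=r_{\eta'}^*(1_Z\otimes r_\eta^*)\colon Z\otimes Y\otimes X'\to X' .
\]
Such elements $y$ span a $\sigma$-weakly dense subspace of $M$. So the $\sigma$-weakly closed span of the operators \eqref{eq:snake} contains $N(\xi,y,\eta)$ for every $y\in M$. Taking $y=((\id\otimes\omega_{\eta,\xi})U^Y)^*$ and using the adjoint of \eqref{eq:overlap} with $Z=Y$, we see that it contains
\[
(\ell_\xi\ell_\xi^*\otimes1_{X'})(1_X\otimes r_\eta r_\eta^*).
\]
Summing over $\xi$ and $\eta$ in an orthonormal basis of $Y$ gives the identity, because $U^Y$ is unitary.

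Since $X'\cong X$, there is an isometry $v'\colon\un\to X'$ in $\DD$. Compression by $v\otimes1_Y\otimes v'$ is a normal unital map $\End(X\otimes Y\otimes X')\to\DD(Y,Y)$. It sends \eqref{eq:snake} to the nuclear morphism given by $\zeta=(v^*\otimes1)\zeta_0v$ and $\epsilon=v'^*\epsilon_0(1\otimes v')$.
\end{proof}

\begin{proposition}\label{prop:dual}
Every object of $\DD$ is a countable orthogonal direct sum of objects which have conjugates.
\end{proposition}

\begin{proof}
Let $Y$ be a representation and $q\in\DD(Y,Y)$ a non-zero projection. By Lemma \ref{lem:nuclear} there is a nuclear $f$ with $f_1=qfq\neq0$. For small $s>0$, the spectral projection $1_{[s,\infty)}(f_1^*f_1)$ is non-zero and is majorised by $q$. It is a left multiple of $f_1$, hence nuclear. Let $Y_1$ be the corresponding subobject. Its identity is nuclear, say
\[
(1\otimes\epsilon)(\zeta\otimes1)=1_{Y_1}.
\]
Then $(\epsilon\otimes1)(1\otimes\zeta)$ is an idempotent endomorphism of $Z$. Replacing $Z$ by the range of this idempotent, we obtain both duality equations for $(\zeta,\epsilon)$. Thus $\zeta$ and $\epsilon^*$ solve the conjugate equations for $Y_1$. The statement follows by a maximality argument and separability of $H\otimes Y$.
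\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:functor}]
Let $\DD_0\subseteq\DD$ be the full subcategory of objects with conjugates. Its unit is simple by Lemma \ref{lem:simple}. So it is closed under tensor products, finite direct sums and subobjects, and each of its objects is a finite direct sum of irreducible ones \cite{LR}. Let $\mc F_0$ be a functor on $\DD_0$ as in Theorem \ref{thm:DR}.

For irreducible $\pi\in\DD_0$ and any $Y\in\DD$, the space $\DD(\pi,Y)$ is a separable Hilbert space with inner product $s^*s'\in\DD(\pi,\pi)=\CC$. Define
\[
\mc F(Y)=\bigoplus_\pi\DD(\pi,Y)\otimes\mc F_0(\pi),
\]
where $\pi$ runs over the irreducible objects up to isomorphism, and let morphisms act by composition. This is a normal $*$-functor which extends $\mc F_0$. By Proposition \ref{prop:dual}, for every $Y$ there are countably many isometries $s_i\colon\pi_i\to Y$ with $\sum_is_is_i^*=1$. In particular $\mc F$ is faithful and $\mc F(Y)$ is separable.

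If $s'_j\colon\pi'_j\to Y'$ is such a family for $Y'$, then $\sum_{i,j}s_is_i^*\otimes s'_js_j'^*=1$. Hence the tensor structure of $\mc F_0$ extends uniquely to natural unitaries $\mc F(Y)\otimes\mc F(Y')\to\mc F(Y\otimes Y')$. Their associativity and compatibility with the symmetry can be checked on the summands. Composing with the functor $\Rep(\GG)\to\DD$ proves the theorem.
\end{proof}

\section{Reconstruction of the group}\label{sec:group}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $(\GG,\RM)$ be a second countable triangular locally compact quantum group. There are a second countable locally compact group $G$ and a central element $z\in G$ with $z^2=1$ such that $(\GG,\RM)$ is a twist of $(G,z)$.
\end{theorem}

\begin{proof}
Let $\mc F$ be the functor of Theorem \ref{thm:functor}. We identify $\mc F(Y\otimes Z)$ with $\mc F(Y)\otimes\mc F(Z)$ and write $\wt{\mc F}(Y)=\mc F(Y)\oplus Y$. Let $\mc Q$ be the commutant of $\wt{\mc F}(\End(X))$ in $\B(\wt{\mc F}(X))$, and let $e$ be the projection onto $\mc F(X)$. Both summands are faithful normal representations of $\End(X)=\wh M'$. So $e$ and $1-e$ have central support $1$, and $(1-e)\mc Q(1-e)=\wh M$. Put $\mc P=e\mc Qe$.

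Suppose that $Y$ is a multiple of $X$, with isometric intertwiners $s_i\colon X\to Y$ such that $\sum_is_is_i^*=1$. For $T\in\mc Q$ let
\[
T_Y=\sum_i\wt{\mc F}(s_i)\,T\,\wt{\mc F}(s_i)^* .
\]
This operator does not depend on the $s_i$ and is natural in $Y$. The map $T\mapsto T_Y$ is a faithful normal unital $*$-homomorphism. By Fell absorption we can take $Y=X\otimes X$. The space $\wt{\mc F}(X\otimes X)$ is the range of $e\otimes e+(1-e)\otimes(1-e)$ in $\wt{\mc F}(X)\otimes\wt{\mc F}(X)$, and $T_{X\otimes X}$ commutes with the image of $\End(X)\otimes\End(X)$. Hence
\[
\Delta_{\mc Q}^{op}(T)=T_{X\otimes X}
\]
defines a faithful normal $*$-homomorphism $\Delta_{\mc Q}\colon\mc Q\to\mc Q\bar\otimes\mc Q$. It is coassociative, since both iterates of $\Delta^{op}_{\mc Q}$ send $T$ to $T_{X\otimes X\otimes X}$. It restricts to $\wh\Delta$ on $\wh M$, because $U^{X\otimes X}=(\id\otimes\wh\Delta^{op})\ww$. Thus $\mc Q$ links $(\mc P,\Delta_{\mc P})$ and $(\wh M,\wh\Delta)$, where $\Delta_{\mc P}$ is the restriction of $\Delta_{\mc Q}$. By Theorem \ref{thm:DC}, $(\mc P,\Delta_{\mc P})$ is a locally compact quantum group.

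The grading operator $z$ of $\mc F(X)$ lies in $\mc P$, and $\Delta_{\mc P}(z)=z\otimes z$. We have $c_{X,X}=\RM\Sigma$ and $\mc F(c_{X,X})=\Rz\Sigma$. Naturality of $T_{X\otimes X}$ with respect to $c_{X,X}$ gives \eqref{eq:twist} for $T\in e\mc Q(1-e)$. For $T\in\mc P$ it gives
\begin{equation}\label{eq:supercocomm}
\Delta_{\mc P}^{op}(T)=\Rz\Delta_{\mc P}(T)\Rz .
\end{equation}

We claim that $z$ is central in $\mc P$. Let $q_\pm=\frac12(1\pm z)$ and let $\mc O$ be the space of $\omega\in\mc P_*$ with $\omega=\omega(q_+\cdot q_-)$. By \eqref{eq:supercocomm}, $\omega*\omega'=-\omega'*\omega$ for $\omega,\omega'\in\mc O$. Let $S_{\mc P}$ be the antipode of $\mc P$ and $\lambda_{\mc P}$ the (injective) regular representation of $\mc P_*$. The functionals $\omega$ for which $\omega^\sharp=\ov{\omega(S_{\mc P}(\cdot)^*)}$ extends to an element of $\mc P_*$ are dense, and they satisfy $\lambda_{\mc P}(\omega^\sharp)=\lambda_{\mc P}(\omega)^*$ \cite{KVvN}. As $z$ is group-like, $S_{\mc P}(q_\pm)=q_\pm$. So such functionals are also dense in $\mc O$, and $\omega\in\mc O$ implies $\omega^\sharp\in\mc O$. For these $\omega$ we obtain
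\[
\lambda_{\mc P}(\omega)^*\lambda_{\mc P}(\omega)=-\lambda_{\mc P}(\omega)\lambda_{\mc P}(\omega)^*,
\]
and so $\omega=0$. Hence $\mc O=0$, that is, $q_+\mc Pq_-=0$. This proves the claim.

By \eqref{eq:supercocomm}, $\Delta_{\mc P}$ is now cocommutative. A cocommutative locally compact quantum group is the group von Neumann algebra of a locally compact group $G$, and its group-like unitaries are the elements of $G$; see \cite{ES,KV}. Thus $z$ is a central element of $G$ with $z^2=1$. The group $G$ is second countable because $\mc F(X)$ is separable.
\end{proof}

\begin{corollary}\label{cor:char}
A second countable locally compact quantum group is a twist of a locally compact group if and only if it admits a triangular $\mathrm{R}$-matrix.
\end{corollary}

\begin{proof}
One implication is Theorem \ref{thm:main}. Conversely, let $\mc Q$ link $\vN(G)$ and $\wh M$. Choose $T_i\in\mc N$ with $\sum_iT_i^*T_i=1-e$, and put $\RM=\sum_i\Delta_{\mc Q}^{op}(T_i)^*\Delta_{\mc Q}(T_i)$. Cocommutativity of $\vN(G)$ gives
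\[
\Delta_{\mc Q}^{op}(T)\RM=\Delta_{\mc Q}(T)\qquad(T\in\mc N),
\]
and this identity determines $\RM$. It implies that $\RM$ is an isometry with $\RM_{[21]}\RM=1$ and $\RM\wh\Delta(\cdot)=\wh\Delta^{op}(\cdot)\RM$. Right multiplication by either $(\wh\Delta\otimes\id)\RM$ or $\RM_{[13]}\RM_{[23]}$ sends $(\Delta_{\mc Q}\otimes\id)\Delta^{op}_{\mc Q}(T)$ to $(\Delta_{\mc Q}\otimes\id)\Delta_{\mc Q}(T)$, so these two operators agree. The second bicharacter identity follows from the first and $\RM_{[21]}=\RM^*$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} provides a Galois co-object. If $\wh M$ and $\vN(G)$ are both properly infinite, then $e$ and $1-e$ are equivalent, and $(\GG,\RM)$ is given by an ordinary dual $2$-cocycle as in \eqref{eq:cocycle}. This can always be arranged by taking the direct product of $\GG$ with the real ``$ax+b$'' group, whose von Neumann algebra is properly infinite.
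\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Example 1}
Let $\GG=\ZZ/2$ with the $\mathrm{R}$-matrix $\Rz$, where $z$ is the non-trivial element. The symmetry on the tensor square of the sign representation is $-1$. The ordinary flip on the tensor square of a non-zero Hilbert space is never $-1$. So the grading in Theorem \ref{thm:functor} and the element $z$ in Theorem \ref{thm:main} cannot be omitted.

\subsection{Example 2}
Let $\GG=\RR^2$ and $\RM=e^{i\varsigma}$, where $\varsigma$ is a symplectic form on the dual group. One can take $G=\RR^2$, $z=1$ and $\Omega=e^{-i\varsigma/2}$ in \eqref{eq:cocycle}. Here $\mathrm{L}^\infty(\GG)$ is commutative, but its two copies in the braided tensor square satisfy Weyl relations instead of commuting. So even for an abelian group, the commuting operator of Theorem \ref{thm:v} cannot simply be read off from the function algebra.

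\subsection{Example 3}
Let $G=Q\ltimes V$, where $V$ is abelian and $Q$ has a free orbit of full measure in $\wh V$. Bieliavsky, Gayral, Neshveyev and Tuset \cite{BGNT} construct a dual $2$-cocycle on $G$ and identify the twisted quantum group with a self-dual bicrossed product of two copies of $Q$. By Corollary \ref{cor:char} it is triangular. For $G=\mathrm{GL}_n(\RR)\ltimes\mathrm{M}_n(\RR)$ with $n\ge2$, the group is neither amenable nor unimodular. It is because of examples like these that no such assumptions are made in Section \ref{sec:cloning}.

\section{Appendix}

\subsection{Strong left invariance}
The following form of strong left invariance is known; compare \cite[Section 5]{KV}. We include its short proof.

\begin{lemma}\label{lem:KMS}
For $s,t\in\mf M_\vp$ we have $P_{\vp_t}(s)=R(P_{\vp_s}(t))$.
\end{lemma}

\begin{proof}
By linearity we may assume $s=x^*x$ and $t=y^*y$ with $x,y\in\mf N_\vp$. Recall that $x'J\Lambda(y)=JyJ\Lambda(x')$ for $x'\in\mf N_\vp$. Applying this to the slices $x'=P'_\mu x$, we get
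\[
\Delta(x)(\xi\otimes J\Lambda(y))=(1\otimes JyJ)\ww^*(\xi\otimes\Lambda(x))\qquad(\xi\in\LdG).
\]
Therefore $P_{\vp_t}(s)=(\id\otimes\omega_{\Lambda(x)})(\ww(1\otimes JtJ)\ww^*)$. By \eqref{eq:J},
\[
\wh JP_{\vp_t}(s)\wh J=(\id\otimes\omega_{J\Lambda(x)})(\ww^*(1\otimes t)\ww)=P_{\vp_s}(t).
\]
Both sides are self-adjoint, so this is the claim.
\end{proof}

\subsection{Moments of the modular element}

\begin{lemma}\label{lem:moments}
Let $(\GG,\RM)$ be triangular. There is a unit vector $\zeta\in X\otimes X$ such that $(\omega_\zeta\iota_i)(\delta)<\infty$ for $i=1,2$.
\end{lemma}

\begin{proof}
Since $\Delta(\delta^{is})=\delta^{is}\otimes\delta^{is}$, the unitary $\delta^{is}$ defines a one-dimensional representation $Y_s$. It is also the left field $\ell_1\colon X\to X\otimes Y_s$. Thus $u_s=\iota_1(\delta^{is})$ and $u'_t=\iota_2(\delta^{it})$ are intertwiners acting on different factors of $X\otimes X$. They therefore commute up to the braiding of $Y_s$ and $Y_t$, which is a scalar. Both $u$ and $u'$ are strongly continuous one-parameter groups, so
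\[
u_su'_t=e^{ic_0st}u'_tu_s
\]
for some $c_0\in\RR$. Take $\zeta_0\neq0$. For large $N$ the vector
\[
\zeta=\iint e^{-N(s^2+t^2)}u_su'_t\zeta_0\,ds\,dt
\]
is non-zero. A change of variables shows that $r\mapsto u_r\zeta$ and $r\mapsto u'_r\zeta$ extend to entire functions. Hence $\zeta$ lies in the domains of $\iota_1(\delta)^{1/2}$ and $\iota_2(\delta)^{1/2}$, and it remains to normalise it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGNT} P.~Bieliavsky, V.~Gayral, S.~Neshveyev, L.~Tuset, \emph{Quantization of subgroups of the affine group}, J. Funct. Anal. 280 (2021); arXiv:1906.01889.

\bibitem{DCGalois} K.~De Commer, \emph{Galois objects and cocycle twisting for locally compact quantum groups}, J. Operator Theory 66 (2011), 59--106.

\bibitem{DCMorita} K.~De Commer, \emph{Comonoidal $W^*$-Morita equivalence for von Neumann bialgebras}, J. Noncommut. Geom. 5 (2011), 547--571; arXiv:1004.0824.

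\bibitem{DCK} K.~De Commer, J.~Krajczok, \emph{Braided tensor product of von Neumann algebras}, arXiv preprint, December 2024.

\bibitem{DCK2} K.~De Commer, J.~Krajczok, \emph{The standard construction for cocycle twisted and braided tensor product $W^*$-algebras}, arXiv:2508.00595.

\bibitem{Deligne1} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift, Vol.~II, Birkh\"auser, 1990, 111--195.

\bibitem{Deligne2} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002), 227--248.

\bibitem{DR} S.~Doplicher, J.~E.~Roberts, \emph{A new duality theory for compact groups}, Invent. Math. 98 (1989), 157--218.

\bibitem{Drinfeld} V.~G.~Drinfeld, \emph{On constant quasiclassical solutions of the Yang--Baxter quantum equation}, Soviet Math. Dokl. 28 (1983), 667--671.

\bibitem{ES} M.~Enock, J.-M.~Schwartz, \emph{Kac algebras and duality of locally compact groups}, Springer, 1992.

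\bibitem{EG} P.~Etingof, S.~Gelaki, \emph{The classification of triangular semisimple and cosemisimple Hopf algebras over an algebraically closed field}, Internat. Math. Res. Notices (2000), 223--234.

\bibitem{KaV} V.~A.~Kaimanovich, A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{KS} H.~Kesten, B.~P.~Stigum, \emph{Additional limit theorems for indecomposable multidimensional Galton--Watson processes}, Ann. Math. Statist. 37 (1966), 1463--1481.

\bibitem{Kustermans} J.~Kustermans, \emph{Locally compact quantum groups in the universal setting}, Internat. J. Math. 12 (2001), 289--338.

\bibitem{KV} J.~Kustermans, S.~Vaes, \emph{Locally compact quantum groups}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 837--934.

\bibitem{KVvN} J.~Kustermans, S.~Vaes, \emph{Locally compact quantum groups in the von Neumann algebraic setting}, Math. Scand. 92 (2003), 68--92.

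\bibitem{LR} R.~Longo, J.~E.~Roberts, \emph{A theory of dimension}, $K$-Theory 11 (1997), 103--159.

\bibitem{MW} J.~McNamara, Z.~Wang, \emph{Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories}, arXiv:2607.01322.

\bibitem{MRW} R.~Meyer, S.~Roy, S.~L.~Woronowicz, \emph{Quantum group-twisted tensor products of $C^*$-algebras II}, J. Noncommut. Geom. 10 (2016), 859--888.

\bibitem{MP} E.~Mossel, Y.~Peres, \emph{Information flow on trees}, Ann. Appl. Probab. 13 (2003), 817--844.

\bibitem{Muger} M.~M\"uger, \emph{Abstract duality theory for symmetric tensor $*$-categories}, appendix to H.~Halvorson, \emph{Algebraic quantum field theory}, in: Philosophy of Physics, North-Holland, 2007.

\bibitem{OS} K.~Osterwalder, R.~Schrader, \emph{Axioms for Euclidean Green's functions}, Comm. Math. Phys. 31 (1973), 83--112.

\bibitem{Stormer} E.~St\o rmer, \emph{Symmetric states of infinite tensor products of $C^*$-algebras}, J. Funct. Anal. 3 (1969), 48--68.

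\end{thebibliography}

\end{document}
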